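\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title[Fano varieties without K-semistable models]{Fano varieties without K-semistable birational models}
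\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge 38$ we construct a terminal Fano variety that is not birational to any K-semistable klt Fano variety. Its birational class thus contains no K\"ahler--Einstein Fano variety. We also prove that every variety of Fano type is stably birational to a K\"ahler--Einstein Fano variety. The number of variables that we add is explicit, and our examples show that it is optimal up to one among torus-equivariant models.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim and scope}
The ground field is $\C$, and a \emph{Fano variety} is a projective variety with klt singularities and ample anticanonical divisor. Such a variety carries a K\"ahler--Einstein metric if and only if it is K-polystable \cite{Ber16,LXZ22}. Many Fano varieties are not even K-semistable, but this is often the fault of the chosen birational model. The blow-up of $\P^2$ at a point is unstable, and so is every singular weighted projective space, yet they are birational to projective spaces. This leads to the question that we settle here:

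\smallskip
\begin{center}
\emph{Is every Fano variety birational to a K-semistable Fano variety?}
\end{center}
\smallskip

\noindent A positive answer would make every birational class of Fano varieties appear in a K-moduli stack. To give a negative answer, one has to control all Fano varieties in a birational class. These may have any Picard rank and arbitrarily bad klt singularities, and they need not form a bounded family.

We show that the answer is negative (Theorem~\ref{thA}), and that it becomes positive if \emph{birational} is replaced by \emph{stably birational} (Theorem~\ref{thB}).

Both results come from the study of the Fano varieties $Y$ on which a torus $\Gm^k$ acts with a prescribed field of invariants $\C(X)$. Birational models of $X$ are the case $k=0$. For the negative result, we construct $X$ with an anticanonical section that vanishes to a high order along one divisor, and we prove that this section stays regular on every such $Y$, where it violates stability. For the positive result, we raise the dimension of $Y$ without raising the order of vanishing of its anticanonical sections.

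\subsection{Statement of the main results}
We write $\delta$ for the stability threshold, so that K-semistability means $\delta\ge 1$ (see \S\ref{sec:K}).

\begin{theoremA}\label{thA}\emph{(proved in \S\ref{sec:proofs})}
For every $n\ge 38$ there are a $\Q$-factorial terminal Fano variety $X_n$ of dimension $n$ and Picard rank one, and an integer $s_n>n+1$, such that every Fano variety $Y$ birational to $X_n$ satisfies
\[\delta(Y)\le \frac{n+1}{s_n}<1.\]
In particular, $X_n$ is not birational to any K-semistable Fano variety. Moreover, $(n+1)/s_n$ tends to $0$ as $n$ tends to infinity.
\end{theoremA}

The varieties $X_n$ are explicit double covers of weighted projective spaces, and $s_n$ is the Fano index of $X_n$. The same construction gives an example of dimension $35$.

Let $X$ be a variety and let $k\ge 0$. A \emph{model of rank $k$} of $X$ is a normal projective variety $Y$ with a faithful action of $T=\Gm^k$ and an isomorphism $\C(Y)^T\simeq\C(X)$ over $\C$. Such a $Y$ is birational to $X\times\P^k$ (see \S\ref{sec:torus}).

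\begin{theoremA}\label{thB}\emph{(proved in \S\ref{sec:proofB})}
Let $X$ be a Fano variety of dimension $n\ge 1$, and let $k\ge 1$ be an integer such that
\[(n+k+1)\,\delta(X)>n+1.\]
Then $X$ has a model of rank $k$ that is a K-polystable Fano variety. In particular, $X\times\P^k$ is birational to a K-polystable Fano variety.
\end{theoremA}

The next result extends Theorem~\ref{thA} to pairs and to torus actions. It shows that the bound of Theorem~\ref{thB} is optimal up to one.

\begin{theoremA}\label{thC}\emph{(proved in \S\ref{sec:proofs})}
Let $n\ge 38$ and $k\ge 0$.
\begin{enumerate}
\item\label{C1} Let $Y$ be a model of rank $k$ of $X_n$, and let $\Delta$ be a $\Gm^k$-invariant $\Q$-divisor whose non-zero coefficients are at least $\frac12$. If $(Y,\Delta)$ is a log Fano pair, then
\[\delta(Y,\Delta)\le\frac{n+k+1}{s_n}.\]
Hence $(Y,\Delta)$ is not K-semistable if $k\le s_n-n-2$.
\item\label{C2} If $k\ge s_n-n$, then $X_n$ has a model of rank $k$ that is a K-polystable Fano variety.
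\end{enumerate}
\end{theoremA}

In terms of metrics we obtain the following.

\begin{corollaryA}\label{corD}
For $n\ge 38$, the variety $X_n$ is not birational to a K\"ahler--Einstein Fano variety, nor to the quotient of such a variety by a finite group. On the other hand, every variety of Fano type is stably birational to a K\"ahler--Einstein Fano variety.
\end{corollaryA}

We do not claim that $38$ is the least possible bound. Our varieties are singular, and we do not decide whether a smooth Fano variety can have the property of Theorem~\ref{thA}. For $k\ge 1$, Theorem~\ref{thC}\eqref{C1} concerns only the models that carry the torus action.

\subsection{Comparison with earlier work}
Krylov \cite{Kry18} found rationally connected varieties that are not birational to any variety of Fano type, and Koll\'ar \cite{Kol17} found conic bundles that are not birational to Calabi--Yau pairs. Theorem~\ref{thA} gives an obstruction of the next kind: the birational class does contain Fano varieties, but all of them are unstable. We know of no published example of this.

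The instability of $X_n$ itself comes from a divisor $D$ with $-K_{X_n}\sim sD$ and $s>n+1$. This is the Lichnerowicz obstruction of Gauntlett, Martelli, Sparks and Yau \cite{GMSY07}. Its algebraic form, that K-semistability forces $\alpha\ge 1/(n+1)$, is due to Fujita and Odaka \cite{FO18}.

Odaka and Okada \cite{OO13} conjectured that birational rigidity implies K-stability (see also \cite{KOW18}). Stibitz and Zhuang \cite{SZ19} proved that a birationally superrigid Fano variety with $\alpha>\frac12$ is K-stable. Our varieties are superrigid by the Noether--Fano inequality, but have small $\alpha$. Superrigidity, however, restricts the Mori fibre spaces in a birational class, whereas Theorem~\ref{thA} is about all its klt Fano members. The class of $X_n$ contains an unbounded family of these (Example~\ref{ex:models}).

The condition that we impose on $X_n$ (Definition~\ref{def:isolated}) is a variant of Pukhlikov's divisorial canonicity \cite{Puk05}, with one divisor exempted. Repeating weights in order to obtain mild singularities on weighted hypersurfaces with few sections of low degree is a known device, see \cite{BPT13}.

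Theorem~\ref{thB} is related to the fact that a Fano variety becomes stable after adding a sufficiently large general boundary \cite{BL22}. We replace the boundary by equations $yz=g$. The stability of threefold singularities of this shape was studied by Collins and Sz\'ekelyhidi \cite{CS19}. Our proof relies on Zhuang's equivariant criterion \cite{Zhu21}.

\subsection{Content of the sections}
Section~\ref{sec:prelim} recalls the facts on K-stability that we use, and computes log discrepancies of torus-invariant valuations. In Section~\ref{sec:obstruction} we introduce isolated divisors and prove that they bound the stability threshold of all models (Proposition~\ref{prop:obstruction}). Section~\ref{sec:stable} contains the proof of Theorem~\ref{thB}. In Section~\ref{sec:examples} we construct the varieties $X_n$ and deduce Theorems~\ref{thA} and~\ref{thC} and Corollary~\ref{corD}.

\section{Preliminaries}\label{sec:prelim}

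\noindent\textbf{Notation.}
For singularities of pairs we follow \cite{KM98}. A \emph{log Fano pair} is a projective klt pair $(Y,\Delta)$, where $\Delta$ is an effective $\Q$-divisor and $-(K_Y+\Delta)$ is ample. The variety $Y$ is then \emph{of Fano type}. A \emph{divisorial valuation} is a valuation $c\cdot\ord_F$, where $c\in\Q_{>0}$ and $F$ is a prime divisor on a normal birational model. Its log discrepancy is denoted by $A_{Y,\Delta}(c\cdot\ord_F)=c\,A_{Y,\Delta}(F)$. The trivial valuation has log discrepancy $0$. We write $a(F,X)=A_X(F)-1$ for the discrepancy.

\subsection{K-stability}\label{sec:K}
Let $(Y,\Delta)$ be a log Fano pair of dimension $N$, let $L=-(K_Y+\Delta)$, and let $v$ be a divisorial valuation. One sets
\[S(v)=\frac1{\vol(L)}\int_0^\infty\vol(L;v\ge t)\,dt,\qquad \delta(Y,\Delta)=\inf_v\frac{A_{Y,\Delta}(v)}{S(v)}.\]
We write $S_Y$ when the variety has to be specified. For $m$ sufficiently divisible, an \emph{$m$-basis type divisor} is a divisor $\frac1{mh}\sum_{i=1}^h\div(f_i)$, where $f_1,\dots,f_h$ is a basis of $H^0(Y,mL)$. Let $S_m(v)$ be the largest value of $v$ on such a divisor. It is attained by every basis compatible with the filtration defined by $v$. We have $S_m(v)\to S(v)$ and $\delta(Y,\Delta)>0$ \cite{BJ20}.

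\begin{theorem}\label{th:criteria}
Let $(Y,\Delta)$ be a log Fano pair.
\begin{enumerate}
\item \emph{\cite{Fuj19,Li17,FO18,BJ20}} The pair is K-semistable if and only if $\delta(Y,\Delta)\ge 1$.
\item\label{Zhuang} \emph{\cite[Corollary~4.14]{Zhu21}} Let $G$ be a reductive group, possibly disconnected, acting on $(Y,\Delta)$. If $A_{Y,\Delta}(v)>S(v)$ for every $G$-invariant divisorial valuation $v$, then $(Y,\Delta)$ is K-polystable.
\end{enumerate}
\end{theorem}

The following estimate is standard \cite{FO18,BJ20}.

\begin{lemma}\label{lem:S}
If $\Gamma\sim_\Q L$ is effective, then $S(v)\ge v(\Gamma)/(N+1)$.
\end{lemma}
\begin{proof}
For rational $\lambda\in[0,1]$ we have $L\sim_\Q\lambda\Gamma+(1-\lambda)L$. Hence
\[\vol\bigl(L;v\ge\lambda v(\Gamma)\bigr)\ge(1-\lambda)^N\vol(L),\]
and we integrate over $\lambda$.
\end{proof}

\subsection{Anticanonical elements and torus actions}\label{sec:torus}
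We compare anticanonical sections on different models by viewing them inside the function field. Let $K$ be a function field of transcendence degree $n$. An \emph{anticanonical element of degree $m\ge1$} of $K$ is a non-zero element $\sigma$ of $(\bigwedge^n\Omega_{K/\C})^{\otimes -m}$. On each normal model $Z$ of $K$ it has a divisor $\div_Z(\sigma)\sim -mK_Z$. The coefficient $\ord_F(\sigma)$ of a prime divisor $F$ depends only on the valuation $\ord_F$. We put
\[A_\sigma(c\cdot\ord_F)=c\Bigl(1-\frac{\ord_F(\sigma)}{m}\Bigr),\]
and $A_\sigma=0$ on the trivial valuation.

If $(Z,\Delta)$ is a projective pair with function field $K$, then
\[\Gamma_\sigma=\tfrac1m\div_Z(\sigma)-\Delta\sim_\Q-(K_Z+\Delta).\]
The function $A_\sigma$ is the log discrepancy of the sub-pair $(Z,\Delta+\Gamma_\sigma)$, so
\begin{equation}\label{eq:A}
A_{Z,\Delta}(v)=A_\sigma(v)+v(\Gamma_\sigma).
\end{equation}

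Now let $Y$ be a model of rank $k$ of $X$, with torus $T$, and put $K=\C(X)$. A variety with a faithful action of $T$ has an invariant dense open subset of the form $T\times U$ (see for instance \cite[Proposition~2.5.1]{BFT}). Thus $\C(Y)=K(\tau_1,\dots,\tau_k)$, where the $\tau_j$ are algebraically independent over $K$ and the $j$-th factor of $T$ rescales $\tau_j$.

For an anticanonical element $\sigma$ of $K$ of degree $m$ and for $u\in\Z^k$, we put
\[\sigma[u]=\tau^u\,\sigma\otimes\Bigl(\frac{d\tau_1}{\tau_1}\wedge\dots\wedge\frac{d\tau_k}{\tau_k}\Bigr)^{\otimes -m}.\]
These are exactly the anticanonical elements of $\C(Y)$ that are eigenvectors of $T$. For a divisorial or trivial valuation $v$ of $K$ and for $\xi\in\Q^k$, we define a valuation of $\C(Y)$ by
\[v_\xi\Bigl(\sum_u\varphi_u\tau^u\Bigr)=\min_u\bigl(v(\varphi_u)+\langle u,\xi\rangle\bigr)\qquad(\varphi_u\in K).\]

\begin{lemma}\label{lem:torus}
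The valuations $v_\xi$ are exactly the $T$-invariant valuations of $\C(Y)$ that are divisorial or trivial. They satisfy
\[A_{\sigma[u]}(v_\xi)=A_\sigma(v)-\frac{\langle u,\xi\rangle}{m}.\]
\end{lemma}
\begin{proof}
A $T$-invariant valuation filters $K[\tau_1^{\pm1},\dots,\tau_k^{\pm1}]$ by $T$-stable subspaces, and such subspaces are graded. The valuation is therefore given by the formula defining $v_\xi$, where $v$ is its restriction to $K$. The restriction of a divisorial valuation is divisorial or trivial \cite[Lemma~4.1]{BHJ17}.

Conversely, let $v=c\cdot\ord_F$. Choose local coordinates $y_1,\dots,y_n$ at a general point of $F=\{y_1=0\}$. Then $v_\xi$ is monomial in $(y_1,\tau_1,\dots,\tau_k)$, with rational weights $(c,\xi)$. After a monomial change of these $k+1$ variables, it is a multiple of the order of vanishing of the first one. In particular it is divisorial.

The two sides of the asserted formula change in the same way if we change $u$ or multiply $\sigma$ by an element of $K^*$. So we may take $u=0$ and $\sigma=(\frac{dy_1}{y_1}\wedge dy_2\wedge\dots\wedge dy_n)^{\otimes-m}$. Both sides are then zero, because a monomial change of variables preserves $\frac{dy_1}{y_1}\wedge\bigwedge_j\frac{d\tau_j}{\tau_j}$ up to sign. If $v$ is trivial, the same argument applies without the variable $y_1$.
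\end{proof}

\section{An obstruction valid on all models}\label{sec:obstruction}
This section gives a condition on $X$ under which one particular anticanonical section of $X$ is regular, and very singular, on every log Fano model.

\subsection{Isolated divisors}
Let $X$ be a $\Q$-factorial Fano variety of Picard rank one, and let $D$ be a prime divisor with $-K_X\sim sD$ for an integer $s\ge 2$. The \emph{degree} of a $\Q$-divisor $B$ is defined by $B\equiv(\deg B)D$. We say that $B$ is \emph{prime to $D$} if $D$ is not one of its components.

\begin{definition}\label{def:isolated}
The divisor $D$ is \emph{isolated of index $s$} if the following two conditions hold.
\begin{itemize}
\item[(a)] Every prime divisor of $X$ other than $D$ has degree $>2s$.
\item[(b)] There is a rational number $b>s$ with the following property. If $B$ is an effective $\Q$-divisor prime to $D$ with $\deg B\le b$, then $\ord_F(B)\le a(F,X)$ for every exceptional prime divisor $F$ over $X$.
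\end{itemize}
\end{definition}

\subsection{The stability threshold of the models}

\begin{proposition}\label{prop:obstruction}
Suppose that $X$ has an isolated divisor $D$ of index $s$. Let $Y$ be a model of rank $k\ge0$ of $X$, with torus $T$. Let $\Delta$ be a $T$-invariant $\Q$-divisor, with non-zero coefficients at least $\frac12$, such that $(Y,\Delta)$ is a log Fano pair. Then there are an effective $\Q$-divisor $\Gamma\sim_\Q-(K_Y+\Delta)$ and a divisorial valuation $v$ such that
\[v(\Gamma)\ge s\,A_{Y,\Delta}(v).\]
Consequently $\delta(Y,\Delta)\le(\dim Y+1)/s$.
\end{proposition}

\begin{proof}
The last assertion follows from the first by Lemma~\ref{lem:S}. Put $K=\C(X)$. We call an anticanonical element $\sigma$ of $K$ \emph{admissible} if the divisor $\Gamma_{\sigma[0]}$ on $Y$ is effective. Let $\theta$ be an anticanonical element of $K$ of degree one with $\div_X(\theta)=sD$. We will show that $\theta$ is admissible, and take $\Gamma=\Gamma_{\theta[0]}$.

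\smallskip
\emph{Step 1: admissible elements exist.}
Choose $m_0$ such that $-m_0(K_Y+\Delta)$ is a very ample Cartier divisor. Its non-zero sections are the anticanonical elements $\rho$ of $\C(Y)$ of degree $m_0$ with $\Gamma_\rho\ge0$. Choose a basis $\sigma_1[u_1],\dots,\sigma_h[u_h]$ of this space consisting of $T$-eigenvectors. These sections have no common zero. So \eqref{eq:A} and Lemma~\ref{lem:torus} give, for all $v$ and $\xi$,
\begin{equation}\label{eq:max}
A_{Y,\Delta}(v_\xi)=\max_i\Bigl(A_{\sigma_i}(v)-\frac{\langle u_i,\xi\rangle}{m_0}\Bigr).
\end{equation}
Take $v$ trivial. Since $(Y,\Delta)$ is klt, there is no $\xi\in\Q^k$ with $\langle u_i,\xi\rangle>0$ for all $i$. Hence $0$ is in the convex hull of the $u_i$, and there are integers $\lambda_i\ge0$, not all zero, with $\sum\lambda_iu_i=0$. For any such integers, the element $\prod\sigma_i^{\lambda_i}$ is admissible.

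\smallskip
\emph{Step 2: admissibility in terms of $X$.}
Call a prime divisor $F$ over $X$ \emph{visible} if there is a prime divisor $E\subset Y$ such that $\ord_E|_K=c_E\ord_F$ for some integer $c_E\ge1$. Such an $E$ is a component of the divisor of any $\varphi\in K$ with $\ord_F(\varphi)\ne0$. So, for a given $F$, these divisors $E$ are $T$-invariant and finite in number. As $Y$ is normal and projective, we have:
\begin{equation}\label{eq:const}
\text{if $\varphi\in K^*$ and $\ord_F(\varphi)\ge0$ for all visible $F$, then $\varphi$ is constant.}
\end{equation}
For a visible $F$, put
\[\gamma_F=\max_E\Bigl(1-\frac{A_{Y,\Delta}(E)}{c_E}\Bigr),\]
where $E$ runs over the divisors just described. The number $A_{Y,\Delta}(E)$ is $1$ or lies in $(0,\frac12]$. Hence $\gamma_F\in\{0\}\cup[\frac12,1)$.

Let $\sigma$ have degree $m$. The divisor $\Gamma_{\sigma[0]}$ is $T$-invariant. By \eqref{eq:A} and Lemma~\ref{lem:torus}, its coefficient along an invariant prime divisor $E$ is $A_{Y,\Delta}(E)-A_\sigma(\ord_E|_K)$. This is positive if $\ord_E|_K$ is trivial. Therefore
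\begin{equation}\label{eq:adm}
\sigma\text{ is admissible}\iff \tfrac1m\ord_F(\sigma)\ge\gamma_F\text{ for all visible }F.
\end{equation}
Note also that, with $\Lambda=\frac1m\div_X(\sigma)$, every prime divisor $F$ over $X$ satisfies
\begin{equation}\label{eq:ord}
\tfrac1m\ord_F(\sigma)=\ord_F(\Lambda)-a(F,X).
\end{equation}

In Steps 3 to 5 we fix an admissible $\sigma$ and the corresponding divisor $\Lambda$. It has degree $s$, and $\ord_F(\Lambda)\ge a(F,X)$ for every visible $F$.

\smallskip
\emph{Step 3: let $B$ be an effective $\Q$-divisor on $X$, prime to $D$, such that $\ord_F(B)\le\ord_F(\Lambda)$ for every visible prime divisor $F\subset X$. Then $\deg B\le s$.}

Suppose not. After multiplying $B$ by a rational number in $(0,1]$, we may assume that $s<\deg B\le b$. Then $B-\Lambda$ is ample. So there are an integer $l>0$ and a non-constant $\varphi\in K$ with
\[\div_X(\varphi)\ge l(\Lambda-B).\]
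Let $F$ be visible. If $F$ lies on $X$, then $\ord_F(\Lambda-B)\ge0$ by hypothesis. If $F$ is exceptional over $X$, then $\ord_F(B)\le a(F,X)\le\ord_F(\Lambda)$ by condition (b). In both cases $\ord_F(\varphi)\ge0$. This contradicts \eqref{eq:const}.

\smallskip
\emph{Step 4: every prime divisor $F\ne D$ of $X$ is visible with $\gamma_F=0$, and $\Lambda$ is effective.}

If $F$ were not visible, or were visible with $\gamma_F\ge\frac12$, then Step 3 would apply to $\frac12F$. This contradicts condition (a). It follows from \eqref{eq:adm} that
\[\Lambda=cD+B,\]
where $B$ is effective and prime to $D$. Put $\mu=\deg B$. Step 3 applies to $B$ and gives $\mu\le s$. Thus $c=s-\mu\ge0$.

\smallskip
\emph{Step 5: $\theta$ is admissible.}

If $\mu=0$, then $\Lambda=sD$ and there is nothing to prove. Assume $\mu>0$. We check \eqref{eq:adm} for $\theta$. For the prime divisors of $X$ other than $D$ it follows from Step 4, and for $D$ it follows from $s\ge1$.

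Let $F$ be visible and exceptional over $X$. Condition (b), applied to $\frac b\mu B$, gives
\[\frac b\mu\ord_F(B)\le a(F,X)\le c\ord_F(D)+\ord_F(B).\]
Hence $(b-\mu)\ord_F(B)\le c\mu\ord_F(D)$. Since $b-\mu>c\ge0$, we get $\ord_F(B)\le\mu\ord_F(D)$. This means that $\ord_F(\Lambda)\le\ord_F(sD)$. By \eqref{eq:ord},
\[\ord_F(\theta)\ge\tfrac1m\ord_F(\sigma)\ge\gamma_F.\]

\smallskip
\emph{Step 6: choice of the valuation.}
Put $d_i=\ord_D(\sigma_i)$, with $\sigma_i$ as in Step 1. Let $\lambda_i\ge0$ be integers, not all zero, with $\sum\lambda_iu_i=0$. Then $\prod\sigma_i^{\lambda_i}$ is admissible, so $\sum\lambda_id_i\ge0$ by Step 4. By Farkas' lemma there is $\xi\in\Q^k$ such that $d_i+\langle u_i,\xi\rangle\ge0$ for all $i$. Let $v=(\ord_D)_\xi$. By \eqref{eq:max},
\[A_{Y,\Delta}(v)=\max_i\Bigl(1-\frac{d_i+\langle u_i,\xi\rangle}{m_0}\Bigr)\le1.\]
The divisor $\Gamma=\Gamma_{\theta[0]}$ is effective by Step 5, and $A_{\theta[0]}(v)=1-s$ by Lemma~\ref{lem:torus}. So \eqref{eq:A} gives
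\[v(\Gamma)=A_{Y,\Delta}(v)+s-1\ge s\,A_{Y,\Delta}(v).\qedhere\]
\end{proof}

\section{K-polystable models of higher rank}\label{sec:stable}
In this section we prove Theorem~\ref{thB}. The model is constructed in \S\ref{sec:susp}, and its stability is checked in \S\ref{sec:proofB}.

\subsection{Suspensions}\label{sec:susp}

\begin{lemma}\label{lem:susp}
Let $Z$ be an affine klt variety and let $g\ne0$ be a regular function on $Z$. Then $Z'=\{yz=g\}\subset Z\times\A^2$ is a klt variety.
\end{lemma}
\begin{proof}
The morphism $Z'\to Z$ is flat with generic fibre $\Gm$, so $Z'$ is integral. It is Cohen--Macaulay because $Z$ is. Its singular points lie over the singular locus of $Z$ or in $\{y=z=g=0\}$, and both sets have codimension at least two. So $Z'$ is normal. The relative dualising sheaf is generated by $dy/y$, hence $K_{Z'}$ is the pull-back of $K_Z$.

Let $\tilde Z\to Z$ be a log resolution of $(Z,\div(g))$. Write the pull-back of $K_Z$ as $K_{\tilde Z}+\sum c_iE_i$, where $c_i<1$. The variety $\tilde Z'=Z'\times_Z\tilde Z$ is proper and birational over $Z'$. The pull-back of $K_{Z'}$ to it is $K_{\tilde Z'}+\Theta$, where $\Theta$ is the pull-back of $\sum c_iE_i$.

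Locally analytically, $\tilde Z'$ is a toric variety $\{yz=\prod t_i^{m_i}\}$, and the $E_i$ are among the divisors $\{t_i=0\}$ of $\tilde Z$. Along each toric prime divisor of $\tilde Z'$, exactly one $t_i$ vanishes, and it does so to order one. So $\Theta$ is locally a toric divisor with coefficients $<1$. All log discrepancies of $(\tilde Z',\Theta)$ are therefore positive.
\end{proof}

Let $X$ be a Fano variety of dimension $n\ge1$ and let $k\ge1$. Choose $r$ such that $L=-rK_X$ is a very ample Cartier divisor and $R=\bigoplus_mH^0(X,mL)$ is generated in degree one. Choose general elements $g_1,\dots,g_k\in R_2$, with divisors $G_1,\dots,G_k$ on $X$. By Bertini's theorem, the pair $(X,\sum G_j)$ is log canonical. We put
\[R'=R[y_1,z_1,\dots,y_k,z_k]/(y_jz_j-g_j)_{1\le j\le k},\qquad Y=\Proj R',\]
where $y_j$ and $z_j$ have degree one.

The reductive group $G=(\Gm\rtimes\Z/2\Z)^k$ acts on $Y$. Its $j$-th factor acts by $(y_j,z_j)\mapsto(ty_j,t^{-1}z_j)$ and by exchanging $y_j$ and $z_j$. The weight decomposition under the torus $T=\Gm^k$ is
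\begin{equation}\label{eq:weights}
R'_m=\bigoplus_{u\in\Z^k,\ |u|\le m}R_{m-|u|}\cdot\prod_{u_j>0}y_j^{u_j}\prod_{u_j<0}z_j^{-u_j},\qquad |u|=\sum_j|u_j|.
\end{equation}
For $0\ne\ell\in R_1$ we have $\C(Y)=\C(X)(\tau_1,\dots,\tau_k)$ with $\tau_j=y_j/\ell$. We also regard $\ell$ as an anticanonical element of $\C(X)$ of degree $r$.

\begin{lemma}\label{lem:Y}
The variety $Y$ is a Fano variety and a model of rank $k$ of $X$. The divisor $\div_Y(\ell[0])\sim-rK_Y$ is the hyperplane section $\{\ell=0\}$.
\end{lemma}
\begin{proof}
The cone $\Spec R$ is klt \cite[Lemma~3.1]{Kol13}. Applying Lemma~\ref{lem:susp} $k$ times, we see that $\Spec R'$ is klt. Away from its vertex it is a $\Gm$-torsor over $Y$, so $Y$ is klt.

The projection $Y\dashrightarrow X$ is defined outside the zero locus of $R_1$. This locus has dimension $k-1$, hence codimension $n+1\ge2$. On its complement, $Y$ is a fibre product of $k$ suspensions as in Lemma~\ref{lem:susp}, locally over $X$. The relative dualising sheaf is generated by the relative form $\bigwedge_j d\tau_j/\tau_j$, which does not depend on $\ell$. So $\div_Y(\ell[0])$ is there the pull-back of $\div_X(\ell)$, which is $\{\ell=0\}$. In particular, $-K_Y$ is ample.
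\end{proof}

\subsection{Proof of Theorem~\ref{thB}}\label{sec:proofB}
By hypothesis, we may choose $r$ in \S\ref{sec:susp} so large that
\begin{equation}\label{eq:r}
\frac{n+1}{\delta(X)}+\frac1{2r}<n+k+1.
\end{equation}
Let $v'$ be a $G$-invariant divisorial valuation of $\C(Y)$, and let $v$ be its restriction to $\C(X)$. Choose $\ell\in R_1$ that does not vanish on the centre of $v$. By Lemma~\ref{lem:torus} we have $v'=v_\xi$ for some $\xi$. Invariance under the exchange of $y_j$ and $z_j$ gives
\[\xi_j=v'(y_j/\ell)=v'(z_j/\ell)=\tfrac12v(G_j)\ge0.\]
In particular $v$ is not trivial, and $\ell$ does not vanish on the centre of $v'$ in $Y$. From \eqref{eq:A} and Lemmas~\ref{lem:torus} and~\ref{lem:Y} we obtain
\[A_Y(v')=A_{\ell[0]}(v')=A_\ell(v)=A_X(v).\]

We now compute $S_Y(v')$. Choose bases of the spaces $R_i$ that are compatible with $v$. By \eqref{eq:weights} they give a basis of $R'_m$ that is compatible with $v'$. The basis element of weight $u$ coming from $\varphi\in R_{m-|u|}$ has valuation $v(\varphi)+\sum_j|u_j|\xi_j$.

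As $i\to\infty$, the dimension of $R_i$ is asymptotic to a constant times $i^n$, and the mean value of $v$ on the chosen basis of $R_i$ is asymptotic to $irS_X(v)$. Put $t_0=1-|u|/m$ and $t_j=|u_j|/m$. As $m\to\infty$, the basis elements of $R'_m$ are thus distributed on the simplex $t_0+\dots+t_k=1$ with density proportional to $t_0^n$. For this probability measure, the mean of $t_0$ is $\frac{n+1}{n+k+1}$ and the mean of each other $t_j$ is $\frac1{n+k+1}$. Since $R'_m=H^0(Y,-mrK_Y)$ for large $m$, we get
\[S_Y(v')=\frac1{n+k+1}\Bigl((n+1)S_X(v)+\frac1{2r}\sum_{j=1}^kv(G_j)\Bigr).\]

We have $S_X(v)\le A_X(v)/\delta(X)$. We also have $\sum v(G_j)\le A_X(v)$, because $(X,\sum G_j)$ is log canonical. Hence \eqref{eq:r} gives $S_Y(v')<A_X(v)=A_Y(v')$. By Theorem~\ref{th:criteria}\eqref{Zhuang}, the variety $Y$ is K-polystable.\qed

\section{Fano varieties with an isolated divisor}\label{sec:examples}
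It remains to find varieties to which Proposition~\ref{prop:obstruction} applies with $s>n+1$. We describe them in \S\ref{sec:double} and choose their numerical parameters in \S\ref{sec:numbers}.

\subsection{A family of double covers}\label{sec:double}
Let $p_1,\dots,p_t\ge2$ be pairwise coprime integers, with $t\ge2$. Put
\[P=p_1\cdots p_t,\qquad a_i=P/p_i,\qquad a=\min_i a_i.\]
Let $n_1,\dots,n_t$ and $s$ be positive integers with $n=\sum n_i\ge3$. Denoting fractional parts by braces, we put
\[e=1+\sum_i n_ia_i-s,\qquad \eta=\min\Bigl(2,\ \min_{0<j<P}\Bigl(\frac jP+\sum_in_i\Bigl\{\frac j{p_i}\Bigr\}\Bigr)\Bigr).\]

\begin{definition}\label{def:good}
The data $(p_i,n_i,s)$ are \emph{good} if $e$ is a positive multiple of $P$ and
\[n+1<s<\frac a2\Bigl(1-\frac1\eta\Bigr).\]
\end{definition}

We fix good data. Note that they satisfy $\eta>1$ and $a>4s$. Take a variable $w$ of degree $1$, a variable $z$ of degree $e$, and for each $i$ variables $x_{i,1},\dots,x_{i,n_i}$ of degree $a_i$. We define
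\[f=w^{2e}+\sum_{i,l}x_{i,l}^{2e/a_i},\qquad R=\C[w,x,z]/(z^2-f),\qquad X=\Proj R,\]
and $D=\{w=0\}\subset X$. The punctured cone $\hat X=\Spec R\setminus\{0\}$ is smooth, and so is its divisor $\hat D=\{w=0\}$. The ring $R$ is a graded isolated hypersurface singularity of dimension $n+1\ge4$, so it is factorial \cite[Expos\'e~XI]{SGA2}. The element $w$ is prime, since it has degree one.

\begin{lemma}\label{lem:X}
The variety $X$ is a $\Q$-factorial Fano variety of dimension $n$ and Picard rank one, and $-K_X\sim sD$. Moreover:
\begin{enumerate}
\item\label{X1} every exceptional prime divisor $F$ over $X$ satisfies $A_X(F)\ge\eta$, so that $X$ is terminal;
\item\label{X2} every prime divisor of $X$ other than $D$ has degree at least $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
At each point $Q\in\hat X$, one of the coordinates $w,x_{i,l}$ is non-zero. So the stabiliser of $Q$ in $\Gm$ consists of $P$-th roots of unity. Near the image of $Q$, the variety $X$ is the quotient of a smooth slice by this stabiliser.

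Suppose that $\zeta=\exp(2\pi\sqrt{-1}\,j/P)$ fixes $Q$, where $0<j<P$. It fixes $z$, the equation $z^2-f$, and the tangent direction to the orbit of $Q$. Its non-trivial eigenvalues on the slice are thus the same as on the space with coordinates $w,x_{i,l}$. Its age is therefore
\[\frac jP+\sum_in_i\Bigl\{\frac j{p_i}\Bigr\}\ge\eta>1.\]
In particular $\zeta$ is not a quasi-reflection, and the action on $\hat X$ is free in codimension one.

So $X$ is locally analytically a toric cyclic quotient singularity. The log discrepancy of an exceptional toric divisor is either at least the age of some $\zeta\ne1$, or at least $2$ (see \cite[\S4]{Rei87}). A toric resolution thus has positive discrepancies, so every divisor that is exceptional over it has log discrepancy at least $2$ over $X$. This proves \eqref{X1}.

Since $R$ is factorial and the action is free in codimension one, each prime divisor of $X$ is the divisor of a homogeneous prime element $\varphi$, and it is linearly equivalent to $(\deg\varphi)D$. Hence the class group of $X$ is generated by $D$. A homogeneous element of degree $<a$ is a scalar multiple of a power of $w$, which gives \eqref{X2}. Finally, adjunction gives $K_X\sim(2e-1-\sum n_ia_i-e)D=-sD$.
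\end{proof}

\begin{lemma}\label{lem:lc}
Let $B$ be an effective $\Q$-divisor on $X$, prime to $D$, with $\deg B\le a/2$. Then $(X,D+B)$ is log canonical.
\end{lemma}
\begin{proof}
Write $B=\frac1h\div(\varphi)$, where $\varphi\in R$ is homogeneous of degree $h\deg B$ and not divisible by $w$. Let $\iota$ be the involution $z\mapsto-z$. Then $\psi=\varphi\cdot\iota(\varphi)\in\C[w,x]$ is weighted homogeneous of degree $2h\deg B\le ah$, and $\psi(0,x)\ne0$.

For any $w_0\in\C$, the polynomial $\psi(w_0,x)$ is non-zero, because its part of highest weighted degree is $\psi(0,x)$. Its ordinary degree is at most $h$. So it has multiplicity at most $h$ at every point.

Let $Q=(w_0,x_0,z_0)\in\hat X$. Let $\mathfrak m$ be the maximal ideal of $Q$ on $\hat X\cap\{w=w_0\}$, and let $\mathfrak n$ be that of $x_0$ in $\A^n$. Suppose that the restriction of $\varphi$ lies in $\mathfrak m^N$. We claim that $\psi(w_0,x)\in\mathfrak n^N$. If $z_0\ne0$, this holds because the projection to $\A^n$ is \'etale at $Q$. If $z_0=0$, then $\psi(w_0,x)$ is an $\iota$-invariant element of $\mathfrak m^{2N}$, and the claim follows from $\mathfrak m=(\mathfrak n,z)$ and $z^2\in\mathfrak n$. Hence $N\le h$.

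Thus the pull-back $\hat B$ of $B$ has multiplicity at most $1$ at every point of $\hat X$, and $\hat B|_{\hat D}$ has multiplicity at most $1$ at every point of $\hat D$. So $(\hat X,\hat B)$ and $(\hat D,\hat B|_{\hat D})$ are log canonical. By inversion of adjunction \cite[Theorem~5.50]{KM98}, so is $(\hat X,\hat D+\hat B)$. This pair is locally a product of a pair on the slice with a disc, and the quotient map from the slice to $X$ is \'etale in codimension one. We conclude by \cite[Proposition~5.20]{KM98}.
\end{proof}

\begin{proposition}\label{prop:X}
The divisor $D$ is isolated of index $s$, and $\delta(X)=(n+1)/s$.
\end{proposition}
\begin{proof}
Condition (a) follows from Lemma~\ref{lem:X}\eqref{X2}, since $a>4s$. For condition (b), put $b=\frac a2(1-\frac1\eta)$, so that $b>s$. Let $B$ be effective and prime to $D$ with $\deg B\le b$. By Lemma~\ref{lem:lc}, the pair $(X,\frac a{2b}B)$ is log canonical. For $F$ exceptional over $X$, Lemma~\ref{lem:X}\eqref{X1} then gives
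\[\ord_F(B)\le\Bigl(1-\frac1\eta\Bigr)A_X(F)\le A_X(F)-1=a(F,X).\]

As $-K_X\sim sD$, we have $S(\ord_D)=s/(n+1)$. Hence $\delta(X)\le(n+1)/s$. Conversely, let $\lambda<(n+1)/s$ be a positive rational number. Write an $m$-basis type divisor as $cD+B$, with $B$ prime to $D$. Then $c\le S_m(\ord_D)$ and $\deg B\le s$. For $m$ large we thus have $\lambda c\le1$ and $\deg(\lambda B)\le n+1\le a/2$. By Lemma~\ref{lem:lc}, the pair $(X,\lambda(cD+B))$ is log canonical. So $A_X(v)\ge\lambda S_m(v)$ for every divisorial valuation $v$. Letting $m\to\infty$ gives $\delta(X)\ge\lambda$.
\end{proof}

The variety $X$ is far from being the only Fano variety in its birational class.

\begin{example}\label{ex:models}
Let $d$ be a positive multiple of $P$, let $g(x)$ be a general weighted homogeneous polynomial of degree $d$, and put
\[Y_d=\Proj R[y]/(yw-g),\qquad\deg y=d-1.\]
The open subsets $w\ne0$ of $Y_d$ and $X$ are isomorphic. By Bertini's theorem on $\hat D$, the affine cone over $Y_d$ is smooth outside the $y$-axis. Its slice $y=1$ has the singularity $z^2=f(0,x)+g^{2e}$. This is semi-quasihomogeneous of degree $2e$, and its weights have sum $2e+s-1>2e$, so it is canonical. The action of $\Gm$ on the cone is free in codimension one. Hence $Y_d$ is klt and $-K_{Y_d}=\mathcal O(s-1)$. The volumes
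\[(-K_{Y_d})^n=(s-1)^n\frac d{d-1}\,D^n\]
are pairwise distinct, so the Fano varieties $Y_d$ form an unbounded family.
\end{example}

\subsection{Choice of the weights}\label{sec:numbers}

\begin{lemma}\label{lem:numbers}
Good data with $\sum n_i=n$ exist for $n=35$ and for every $n\ge38$. They can be chosen so that $s/(n+1)$ tends to infinity with $n$.
\end{lemma}
\begin{proof}
We make two observations. First, if $n_i\ge2p_i$ for all $i$, then $\eta=2$, and the upper bound of Definition~\ref{def:good} reads $4s<a$. Second, replacing $n_i$ by $n_i+p_i$ adds $P$ to $e$ and does not decrease $\eta$. It thus preserves goodness as long as $n+1<s$.

Consider the following data.
\[\begin{array}{|c|c|c|c|c|c|}
\hline
(p_i)&(n_i)&n&s&e&a\\
\hline
(3,4,5,7,11)&(4,5,6,8,12)&35&80&6P&420\\
(3,4,5,7,11)&(7,9,12,20,24)&72&104&12P&420\\
(2,3,5,7,11,13)&(4,6,10,14,28,32)&94&211&13P&2310\\
\hline
\end{array}\]
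The last two rows are good by the first observation.

In the first row we have $n_i=p_i+1$ and $(a_i)=(1540,1155,924,660,420)$. The sum $\sum n_i\{j/p_i\}$ exceeds $2$ unless $j$ is congruent to $1$ modulo one of the $p_i$ and to $0$ modulo the others. In these five cases $j/P$ equals $\frac13,\frac34,\frac45,\frac47,\frac6{11}$. The expression in the definition of $\eta$ then equals $\frac53,2,2,\frac{12}7,\frac{18}{11}$. So $\eta=\frac{18}{11}$ and $\frac a2(1-\frac1\eta)=\frac{245}3>80$. The first row is therefore good.

By the second observation, the three rows yield good data for $38\le n\le78$, for $75\le n\le102$, and for $96\le n\le122$.

Now let $n\ge123$. Let $\Sigma_t$ be the sum of the first $t$ primes. Since $\Sigma_6=41$, there is $t\ge6$ with $3\Sigma_t\le n<3\Sigma_{t+1}$. Take for $p_1,\dots,p_t$ the first $t$ primes, so that $a=p_1\cdots p_{t-1}$, and put $s=(a-2)/4$. Choose $n_i$ with
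\[2p_i\le n_i<3p_i,\qquad n_ia_i\equiv s-1\pmod{p_i}.\]
Then $e$ is a positive multiple of $P$, and $\sum n_i\le n-2$. By adding a multiple of $2$ to $n_1$ and a multiple of $3$ to $n_2$, we arrange that $\sum n_i=n$. Finally,
\[\frac s{n+1}\ge\frac{p_1\cdots p_{t-1}-2}{12\,\Sigma_{t+1}}.\]
For $t=6$ the right-hand side is $2308/696>1$. When $t$ increases by one, the numerator is multiplied by at least $13$, while the denominator is multiplied by at most $3$ by Bertrand's postulate. So the data are good, and $s/(n+1)$ tends to infinity.
\end{proof}

\subsection{Proofs of Theorems~\ref{thA} and~\ref{thC} and of Corollary~\ref{corD}}\label{sec:proofs}
For $n\ge38$, choose good data as in Lemma~\ref{lem:numbers}. Let $X_n$ be the variety of \S\ref{sec:double}, and put $s_n=s$.

\begin{proof}[Proof of Theorem~\ref{thC}]
Part \eqref{C1} follows from Propositions~\ref{prop:X} and~\ref{prop:obstruction}. Since $\delta(X_n)=(n+1)/s_n$, the inequality in Theorem~\ref{thB} reads $n+k+1>s_n$. This gives \eqref{C2}.
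\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
The properties of $X_n$ and $s_n$ are given by Lemmas~\ref{lem:X} and~\ref{lem:numbers}. The bound on $\delta(Y)$ is Theorem~\ref{thC}\eqref{C1} with $k=0$ and $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
Let a finite group $G$, possibly trivial, act on a Fano variety $Z$, and suppose that $Y=Z/G$ is birational to $X_n$. Write $K_Z=\pi^*(K_Y+\Delta)$, where $\pi$ is the quotient map. Then $(Y,\Delta)$ is a log Fano pair whose coefficients have the form $1-\frac1m$.

Take $\Gamma$ and $v$ as in Proposition~\ref{prop:obstruction}, and extend $v$ to a divisorial valuation $v'$ of $\C(Z)$. The ramification formula gives $A_Z(v')=A_{Y,\Delta}(v)$. Hence $v'(\pi^*\Gamma)\ge s_nA_Z(v')$, and $\delta(Z)<1$ by Lemma~\ref{lem:S}. A K\"ahler--Einstein Fano variety is K-polystable \cite{Ber16}, so $Z$ is not K\"ahler--Einstein.

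A variety of Fano type is birational to a Fano variety $X$, namely the anticanonical model of a small $\Q$-factorialisation \cite{CG13}. As $\delta(X)>0$, Theorem~\ref{thB} applies to $X$ for all large $k$. The K-polystable Fano variety that it provides is K\"ahler--Einstein by \cite{LXZ22}.
\end{proof}

\begin{thebibliography}{GMSY07}

\bibitem[BPT13]{BPT13} E.~Ballico, R.~Pignatelli, L.~Tasin, \emph{Weighted hypersurfaces with either assigned volume or many vanishing plurigenera}, Comm. Algebra 41 (2013).

\bibitem[Ber16]{Ber16} R.~Berman, \emph{K-polystability of $\Q$-Fano varieties admitting K\"ahler--Einstein metrics}, Invent. Math. 203 (2016).

\bibitem[BFT]{BFT} J.~Blanc, A.~Fanelli, R.~Terpereau, \emph{Connected algebraic groups acting on three-dimensional Mori fibrations}, Int. Math. Res. Not. (2023).

\bibitem[BJ20]{BJ20} H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

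\bibitem[BL22]{BL22} H.~Blum, Y.~Liu, \emph{Openness of uniform K-stability in families of $\Q$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[BHJ17]{BHJ17} S.~Boucksom, T.~Hisamoto, M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

\bibitem[CG13]{CG13} P.~Cascini, Y.~Gongyo, \emph{On the anti-canonical ring and varieties of Fano type}, Saitama Math. J. 30 (2013).

\bibitem[CS19]{CS19} T.~Collins, G.~Sz\'ekelyhidi, \emph{Sasaki--Einstein metrics and K-stability}, Geom. Topol. 23 (2019).

\bibitem[Fuj19]{Fuj19} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[FO18]{FO18} K.~Fujita, Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[GMSY07]{GMSY07} J.~Gauntlett, D.~Martelli, J.~Sparks, S.-T.~Yau, \emph{Obstructions to the existence of Sasaki--Einstein metrics}, Comm. Math. Phys. 273 (2007).

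\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[KOW18]{KOW18} I.-K.~Kim, T.~Okada, J.~Won, \emph{Alpha invariants of birationally rigid Fano three-folds}, Int. Math. Res. Not. (2018).

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[Kol17]{Kol17} J.~Koll\'ar, \emph{Conic bundles that are not birational to numerical Calabi--Yau pairs}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem[KM98]{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, 1998.

\bibitem[Kry18]{Kry18} I.~Krylov, \emph{Rationally connected non-Fano type varieties}, Eur. J. Math. 4 (2018).

\bibitem[Li17]{Li17} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

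\bibitem[LXZ22]{LXZ22} Y.~Liu, C.~Xu, Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

\bibitem[OO13]{OO13} Y.~Odaka, T.~Okada, \emph{Birational superrigidity and slope stability of Fano manifolds}, Math. Z. 275 (2013).

\bibitem[Puk05]{Puk05} A.~Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. 69 (2005).

\bibitem[Rei87]{Rei87} M.~Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46, Part 1 (1987).

\bibitem[SZ19]{SZ19} C.~Stibitz, Z.~Zhuang, \emph{K-stability of birationally superrigid Fano varieties}, Compos. Math. 155 (2019).

\bibitem[Zhu21]{Zhu21} Z.~Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021).

\end{thebibliography}

\end{document}
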